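\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\htop}{h_{\rm top}}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}
\newcommand{\sL}{\mathsf L}\newcommand{\sR}{\mathsf R}
\newcommand{\sa}{\mathsf a}\newcommand{\sbb}{\mathsf b}
\newcommand{\rt}{{\triangleright}}\newcommand{\lf}{{\triangleleft}}
\newcommand{\bl}{{\circ}}

\title{A nearest-neighbour spin chain with a unique ground state\\ and positive residual entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The question whether uniqueness of the ground state implies the third law of thermodynamics is answered for quantum spin systems. It is shown that there are translation-invariant nearest-neighbour Hamiltonians on the infinite chain that have exactly one ground state, and that this pure state has strictly positive entropy density. For interactions with algebraic matrix elements, the possible entropy densities are exactly the non-negative right-computable numbers. The proof constructs a hierarchy of quantum codes that store extensive entropy but leave no information at infinity. It then shows that a dilute gas of virtual probes, performing repeated indirect measurements, enforces all of these codes through a single two-site interaction.
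\end{abstract}

\section{Introduction}

This paper concerns the zero-temperature behaviour of quantum spin systems. The usual explanation of the third law of thermodynamics is that the ground state is non-degenerate. Aizenman and Lieb \cite{AL} showed that the residual entropy is indeed governed by ground-state degeneracy, provided that all boundary conditions are taken into account. For a classical lattice system, it vanishes if the infinite system has only one ground state. We study the quantum version of this statement:
\begin{quote}
\emph{Suppose that a translation-invariant finite-range quantum spin Hamiltonian has exactly one ground state in infinite volume. Must the entropy density of this state vanish?}
\end{quote}

A unique ground state is pure, so its entropy is entanglement entropy. The question is thus the Hamiltonian form of the zero-entropy-density conjecture \cite{FHM,FZ}. The answer is yes for gapped chains, by the area law \cite{Ha}. Pure translation-invariant quasi-free states have zero entropy density, although their block entropy can exceed any given sublinear function \cite{FZ}. Extensive entanglement is known in ground states of \emph{finite} chains \cite{Ir,GH,ZAK}, and positive entropy density is known for \emph{mixed} ground states of degenerate infinite chains; see \cite{FN} for a recent example. None of these results gives an infinite chain with a unique ground state of positive entropy density. Recently, Liu and van Luijk \cite{LvL} proved that a pure translation-invariant state has zero entropy density if and only if it satisfies Haag duality for half-chains.

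We show that the answer is no, already for nearest-neighbour chains. This requires much more than a pure state with positive entropy. The state must be singled out by one finite matrix, and all competing ground states, including those with kinks or defects, must be excluded.

Our construction has a parallel in an idea of Ballesteros, Fraas, Fr\"ohlich and Schubnel \cite{BFFS}. They show that the information surviving in the tail of a long sequence of indirect measurements is carried by central observables, and that conditioning on it produces a new state, dominated by a multiple of the old one. A state dominated by a multiple of a ground state is again a ground state. A chain with a unique ground state must therefore store its entropy in such a way that \emph{no information survives in the tail}. We construct constraints with this property, on longer and longer scales. We then let the chain verify them on itself by repeated indirect measurements, made by probes that appear as quantum fluctuations. Conditioning on the failure of a test cannot change the pure state of the probes, and this forces every test to be passed. Our proofs do not depend on the theorems of \cite{BFFS}.

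The results are Theorems \ref{main}, \ref{tower} and \ref{sim} in Section \ref{NR}. The Hamiltonian is described in Section \ref{Ex}, and the proofs are in Section \ref{Pr}. Appendix \ref{App} lists, as Items A--F, the known results that we use.

\subsection{The general framework}

A \emph{chain} is the $C^*$-algebra $\bigotimes_{\Z}M_D(\mathbb C)$, with translations $\tau_x$. For a state $\rho$ and a finite interval $I$, we write $\rho_I$ for the reduced density matrix and $S(\rho_I)$ for its von Neumann entropy. The \emph{entropy density} of a translation-invariant state is
$$s(\rho):=\lim_{n\to\infty}\frac1n S(\rho_{[1,n]}).$$

A self-adjoint operator $h$ on the sites $0,1$ defines the formal Hamiltonian $H=\sum_x\tau_x(h)$. A \emph{ground state} is a state $\rho$ such that
\begin{equation}\label{gs}
\rho\big(A^*[H,A]\big)\geq0\qquad\text{for all local }A .
\end{equation}
Ground states are not assumed to be translation-invariant.

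A \emph{channel on $I$} is a map $T(B)=\sum_iA_i^*BA_i$, where the $A_i$ are supported in $I$ and $\sum_iA_i^*A_i=1$. In $[H,A]$ and in $T(H)-H$, only finitely many terms of $H$ contribute.

A real number is \emph{right-computable} if it is the limit of a non-increasing sequence of rationals produced by an algorithm.

\subsection{New results}\label{NR}

\subsubsection{The entropy density of unique ground states}

\begin{theorem}\label{main}
For a number $s\geq0$, the following are equivalent.
\begin{enumerate}
\item[(i)] There are $D<\infty$ and a nearest-neighbour interaction $h$ with algebraic matrix elements that has exactly one ground state $\rho$, and $s(\rho)=s$.
\item[(ii)] The number $s$ is right-computable.
\end{enumerate}
In particular, the unique ground state of a translation-invariant nearest-neighbour chain can satisfy $S(\rho_I)\geq|I|\log2$ for every interval $I$.
\end{theorem}

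The same numbers arise as entropies of two-dimensional classical shifts of finite type \cite{HM}. Here they arise in one dimension, and from a single pure state.

\begin{corollary}\label{third}
Let $h$ be as in Theorem \ref{main}(i), with $s>0$, and let $\rho_\beta$ be a translation-invariant equilibrium state at inverse temperature $\beta$. As $\beta\to\infty$, the states $\rho_\beta$ converge to the pure state $\rho$, while $s(\rho_\beta)\to s>0$. Moreover, $\rho$ violates Haag duality for half-chains.
\end{corollary}

Uncoupled parallel copies of the chain give nearest-neighbour examples on every lattice $\Z^\nu$. Their ground state is unique by Item D.

\subsubsection{Towers of tests}

Consider a \emph{data chain} with $q$ qubits per site. A \emph{test of width $R$} is a quantum circuit $C$ on the sites $1,\dots,R$, each supplied with one ancilla qubit. The allowed gates are NOT, CNOT, SWAP, Toffoli and controlled-Hadamard, each acting within two neighbouring sites. The ancillas start in the state $0$, and the test fails if the ancilla at site $1$ ends in the state $1$. Failure is thus described by the operator
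$$g:=\langle0|\,C^*\,\kb11_{\rm anc,1}\,C\,|0\rangle_{\rm anc}\geq 0$$
on the data. A state $\varphi$ \emph{passes} the test if $\varphi(\tau_x g)=0$ for all $x\in\Z$.

\begin{definition}
A \emph{tower} is a sequence of tests $C_1,C_2,\dots$, produced by an algorithm, with widths $R_1<R_2<\cdots$ and failure operators $g_1,g_2,\dots$, that has the following properties.
\begin{enumerate}
\item[(T1)] Exactly one state $\omega$ of the data chain passes all the tests.
\item[(T2)] For every $k$, there is a channel $T_k$ on $[-R_k,R_k]$ such that $(\omega_{\leq0}\otimes\omega_{>0})\circ T_k$ passes $C_1,\dots,C_k$.
\end{enumerate}
\end{definition}

Here $\omega_{\leq0}$ and $\omega_{>0}$ are the restrictions of $\omega$ to the two half-chains. By (T1), $\omega$ is translation-invariant. Property (T2) says that a cut can be repaired locally, up to any given level.

\begin{theorem}\label{tower}
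For every right-computable $s\geq0$ and every $q$ with $q\log2>s$, there is a tower with $s(\omega)=s$.
\end{theorem}

\subsubsection{Nearest-neighbour Hamiltonians associated with towers}

\begin{theorem}\label{sim}
For every tower, there is a nearest-neighbour interaction with matrix elements in $\mathbb Q(\sqrt2)$ that has exactly one ground state $\rho$. This state satisfies $s(\rho)=s(\omega)$.
\end{theorem}

We make no attempt to keep $D$ small. We do not know whether the interaction can be chosen frustration-free.

\subsection{Credits}

Encoding a computation in a ground state goes back to Feynman and Kitaev \cite{KSV}. Translation-invariant clocks with a sweeping head are due to Gottesman and Irani \cite{GI}, and chains divided into computing segments appear in \cite{BCLP}. We make Turing machines reversible by keeping a log, as Bennett does \cite{Be}. Lemma \ref{flat} uses Newman's diamond argument \cite{Ne}. The markers in Lemma \ref{hide} follow Krieger \cite{Kr}. Adding parity checks on all scales at a small cost in entropy is in the spirit of Ornstein and Weiss \cite{OW}. Treating diagonal and off-diagonal operators separately is familiar from Calderbank--Shor--Steane codes \cite{CS}.

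\section{Example: a chain that measures itself}\label{Ex}

We fix a tower and describe the interaction of Theorem \ref{sim}.

\medskip\noindent\textit{The controller.}
We use a deterministic Turing machine with cells $1,2,\dots$. It starts at cell $1$ on a blank tape, moves by one cell in each step, never leaves the tape and never halts. Each transition also applies an allowed gate, or the identity, to the data and ancilla qubits of the two cells between which the machine moves. The machine never reads these qubits.

Its program is as follows. For $k=1,2,\dots$, it computes the description of $C_k$, visits cell $R_k$, applies $C_k$, returns to cell $1$, passes through a special state called \emph{test}, and then applies $C_k^{-1}$. Hence, when it is in the test state for the $k^{\rm th}$ time, the product of all gates applied so far is $C_k$.

\medskip\noindent\textit{The sites.}
Each site carries a \emph{clock} with the nine basis states
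$$\bl,\quad \sL,\quad \sL^*,\quad \sR,\quad \sR^*,\quad \sa,\quad \sbb,\quad \rt,\quad \lf,$$
and a \emph{fibre}. The fibre consists of the $q$ data qubits and four \emph{work registers}, each with a blank state $0$:
\begin{itemize}
\item the ancilla qubit;
\item a \emph{tape} register, holding a tape symbol and possibly a state of the machine;
\item a \emph{carrier} and a \emph{log}, each holding either $0$ or a pair of values of the tape register.
\end{itemize}

\noindent\textit{The moves.}
Two neighbouring clocks can make the following eight \emph{forward moves}. Each comes with a unitary gate on the two fibres.
\begin{equation}\label{rules}
\begin{array}{ll}
\bl\bl\to\sL^*\sR & \text{gate }G_{\rm start},\\[2pt]
\sL^*\sbb\to\sL\rt,\quad \sL^*\sR\to\sL\sR^*,\quad \rt\sbb\to\sa\rt,\quad \rt\sR\to\sa\sR^*\qquad & \text{gate }G_{\rm step},\\[2pt]
\sR^*\bl\to\lf\sR & \text{gate }G_{\rm log},\\[2pt]
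\sa\lf\to\lf\sbb,\quad \sL\lf\to\sL^*\sbb & \text{gate }1.
\end{array}
\end{equation}
Their inverses are called \emph{backward moves}. The first move creates a \emph{probe}. Its head sweeps back and forth, and each sweep lengthens the probe by one site:
\begin{equation}\label{orbit}
\sL^*\sR\to\sL\sR^*\to\sL\lf\sR\to\sL^*\sbb\sR\to\sL\rt\sR\to\sL\sa\sR^*\to\sL\sa\lf\sR\to\sL\lf\sbb\sR\to\sL^*\sbb\sbb\sR\to\cdots
\end{equation}

The gate $G_{\rm start}$ exchanges the values $0$ and (blank symbol, initial state) of the left tape register. The gate $G_{\rm log}$ swaps the carrier and the log of the left site.

To define $G_{\rm step}$, call a pair $u$ of tape values \emph{active} if exactly one of them holds a machine state and the next step moves the machine to the other cell. Let $f(u)$ be the pair after this step, and let $G(u)$ be the gate applied in it. On the left carrier, the two tape registers and the qubits, consider the unitary
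$$|0,u\rangle\otimes\xi\mapsto|u,f(u)\rangle\otimes G(u)\xi,\qquad
|u,f(u)\rangle\otimes\xi\mapsto|0,u\rangle\otimes G(u)^*\xi\qquad(u\text{ active}),$$
which acts as the identity for all other values of the carrier and the tapes. Then $G_{\rm step}$ is this unitary, followed by the swap of the two carriers.

\medskip\noindent\textit{The Hamiltonian.}
Summing over the eight moves $c\to c'$, set
$$M:=\sum\kb{c'}{c}\otimes G_{c\to c'},\qquad M^0:=\sum\kb{c'}{c}.$$
Both are partial isometries. Let $N:=1-\kb\bl\bl$. Let $Q$ be the projection onto the event that the tape register holds the test state and the ancilla equals $1$. Define the on-site projection
$$P:=(1-N)\otimes\big(1-\kb00_{\rm work}\big)+N\otimes Q .$$
The Hamiltonian, and its counterpart for the clocks alone, are
\begin{align}
H&:=\sum_x\big(N_x+\lambda P_x-\lambda(M_x+M_x^*)\big),\label{H}\\
H^0&:=\sum_x\big(N_x-\lambda(M^0_x+M^{0*}_x)\big),\label{H0}
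\end{align}
where $M_x$ and $M_x^0$ act on the sites $x,x+1$. We write $H_\Lambda$ and $H^0_\Lambda$ for the sums of the terms supported in $\Lambda$. We fix a rational $\lambda\in(0,1/48]$ so small that Item E applies to $H^0$.

Each occupied site costs energy, so long probes are rare. We shall see, however, that every test is carried out at every position with non-zero amplitude.

\section{Proofs}\label{Pr}

The key combinatorial step is the following lemma. If $Z$ is a Markov shift (Item F) with a distinguished letter $\star$, let $Z^{(m)}$ be the shift obtained by giving each occurrence of $\star$ an arbitrary label in $\{0,\dots,m-1\}$. Its points are written $(z,t)$.

\begin{lemma}\label{hide}
Let $Y$ be a mixing Markov shift and $n\in\mathbb N$. Let $\varepsilon>0$ and $0<s'<s''<\htop(Y)$, with $\varepsilon,s',s''$ rational. There are a mixing Markov shift $Z$ with a letter $\star$, a power of two $m$, and an injective sliding block code $\iota:Z^{(m)}\to Y$ such that:
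\begin{enumerate}
\item[(a)] $s'<\htop(Z)<s''$.
\item[(b)] Two points in the image of $\iota$ that agree outside an interval of $n$ sites are equal.
\item[(c)] There is a probability distribution $\nu$ such that, for \emph{every} $z\in Z$ and for independent uniform labels $t$, the law of $\iota(z,t)_{[1,n]}$ is within $\varepsilon$ of $\nu$ in total variation.
\end{enumerate}
An algorithm finds $Z$, $m$ and local rules for $\iota$ and $\iota^{-1}$ from the given data.
\end{lemma}

\begin{proof}
\emph{Blocks.} Fix a letter $o$ of $Y$. A \emph{loop} is a word that starts with $o$ and is allowed when followed by $o$. Loops can be concatenated freely. For large $\ell$, there are $e^{\ell\htop(Y)+O(1)}$ loops of length $\ell$. Fix a loop $v$, of length $p$, and call a word \emph{periodic} if any two of its letters at distance $p$ agree.

Let $\ell\geq\max(n,p)$ be a large power of $4$. Discard the boundedly many periodic loops of length $\ell$. Sort the others according to how often they contain each word of length $n$. The number of classes is polynomial in $\ell$, so a largest class $\mathcal G$ satisfies $\ell^{-1}\log|\mathcal G|\to\htop(Y)$. Its elements $b_0,b_1,\dots$ are called \emph{blocks}. Let $\nu$ be their common empirical distribution of subwords of length $n$. Set $m:=\ell^2$, so that $m\leq|\mathcal G|$ for large $\ell$.

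Define the \emph{marker} $w:=v^{6\ell}$, the words $u_1:=wb_0b_1$ and $u_2:=wb_0b_2$, and the \emph{headers}
$$u_1\,b_t\,u_2\,b_t,\qquad 0\leq t<m .$$
A \emph{message} is a string of $\ell^2$ blocks whose indices in odd positions, and whose indices in even positions, each sum to $0$ modulo $|\mathcal G|$. There are $|\mathcal G|^{\ell^2-2}$ messages. Let $L$ be the length of a header plus $\ell^3+m+\ell$. Since $L=\ell^3+O(\ell^2)$, for large $\ell$ there is a set $\mathcal D$ of messages with
$$s'<L^{-1}\log|\mathcal D|<L^{-1}\log(2|\mathcal D|)<s''.$$

\emph{Definition of $Z$ and $\iota$.} The graph of $Z$ consists of cycles that meet only at the vertex $\star$. For each message in $\mathcal D$, there is one cycle of length $L$ and one of length $L+1$. Then $Z$ is mixing, and its entropy $\eta$ solves $|\mathcal D|(e^{-\eta L}+e^{-\eta(L+1)})=1$. This gives (a).

A point of $Z^{(m)}$ is described by the positions $x_j$ of $\star$, their labels $t_j$, and the messages $d_j$ of the cycles starting at $x_j$. We define $\iota(z,t)$ by writing on $[x_j+t_j,\;x_{j+1}+t_{j+1})$ the \emph{frame}
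$$u_1\,b_{t_j}\,u_2\,b_{t_j}\;\;d_j\;\;b_0\cdots b_0\;\;e .$$
Here $e$ is a loop with length in $[\ell,2\ell)$, one such loop being fixed for each length. The length of the frame determines $e$ and the number of blocks $b_0$. This is a sliding block code into $Y$.

\emph{Injectivity and (b).} We claim that $wb_0$ occurs in $\iota(z,t)$ only at the intended places. Let $J$ be the interval occupied by $w$ in some occurrence. It carries a periodic word, so it contains no entire block. An intended marker can meet $J$ only in an initial or a final segment. Suppose that all these overlaps have fewer than $p$ sites. Then at least $4\ell$ consecutive sites of $J$ lie between two markers. At least $2\ell$ consecutive ones among them lie outside the loop $e$, and they contain an entire block. This is impossible.

So $J$ overlaps an intended marker in at least $p$ sites. Suppose that the two occurrences start at different sites $i<i'$. Let $K$ be the length of the longest periodic prefix of $wb_0$, so that $|w|\leq K<|wb_0|$. The letters at $i+K-p$ and $i+K$ differ. But both sites lie in $[i',i'+K)$, which carries a periodic word. This contradiction proves the claim. It follows that $u_1$ and $u_2$ occur only at their intended places, too.

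Now let $\iota(z,t)$ and $\iota(z',t')$ agree outside an interval $I$ of $n\leq\ell$ sites. In each header, one of $u_1,u_2$ avoids $I$, so the frames start at the same sites. One of the two copies of $b_{t_j}$ avoids $I$, so the labels agree, and hence so do the $x_j$. Finally, $I$ meets at most two consecutive blocks of a message, and the two parity conditions determine these. Thus $(z,t)=(z',t')$.

\emph{Proof of (c).} Fix $z$. Let $y(t)$ be $\iota(z,t)$ with every header block $b_{t_j}$ replaced by $b_0$. The interval $[1,n]$ meets a header with probability $O(\ell/m)$, so it suffices to study $y(t)$.

Put $r:=\ell^{3/2}$. For $0\leq i<r$, let $t^{(i)}_j:=t_j+i$ modulo $m$. Then $t^{(i)}$ has the same law as $t$. Only two consecutive frames, with indices determined by $z$, can meet $[1,n]$, and they depend on three labels. If these labels are at most $m-r$, then passing to $t^{(i)}$ translates both frames by $i$, so that
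$$y(t^{(i)})_{[1+i,n+i]}=y(t)_{[1,n]} .$$
Hence the law of $y(t)_{[1,n]}$ is within $3r/m$ of the expected empirical distribution of the $r$ words $y(t)_{[1+i,n+i]}$, $0\leq i<r$.

For every $t$, all but $O(\ell)$ sites of $[1,r]$ are covered by blocks contained in $[1,r]$. So all but $O(\ell+rn/\ell)$ of the $r$ words lie inside such a block, and those that do have empirical distribution $\nu$. The total error is $O(\ell^{-1/2})$, with an explicit constant depending only on $p$ and $n$.

All requirements on $\ell$ can be checked, and they hold for large $\ell$. So $\ell$ can be found by search. The parsing above gives the local rule for $\iota^{-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{tower}}

We regard the data chain as $q$ \emph{tracks} of qubits, and we allow finitely many extra tracks. A \emph{layer} is one of two operations:
\begin{itemize}
\item apply a controlled-Hadamard gate between two given tracks at every site;
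\item add to some tracks, modulo $2$, a sliding block function of the other tracks.
\end{itemize}
Each layer is a product of commuting local unitaries. A finite composition $\Gamma$ of layers therefore acts on states by $\Gamma\psi=\psi\circ\alpha$, where $\alpha$ is an automorphism that commutes with translations. It has a finite \emph{range} $r$, meaning that $\alpha^{\pm1}$ enlarge supports by at most $r$ sites on each side.

Such a map preserves the entropy density. Indeed, the image of the algebra of $[1,n]$ is a tensor factor of the algebra of $[1-r,n+r]$, and the dimension of the complementary factor does not depend on $n$. So Item A applies.

Measuring all qubits in the standard basis assigns to each state a measure on configurations. For a subshift $X$, let $\mathcal S(X)$ be the set of states whose measure is carried by $X$. A \emph{code} is a pair $(Y,\Gamma)$, where $Y$ is a mixing Markov shift of configurations of all tracks, such that
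$$\text{for every }\psi\in\mathcal S(Y),\quad \Gamma\psi=\varphi\otimes\mathbf0\quad\text{for some state $\varphi$ of the data chain.}$$
Here $\mathbf 0$ is the all-zero state of the extra tracks. Let $\mathcal C(Y,\Gamma)$ be the set of these states $\varphi$.

\begin{lemma}\label{refine}
Let $(Y,\Gamma)$ be a code, $k\in\mathbb N$, and let $0<s'<s''<\htop(Y)$ with $s',s''$ rational. One can compute a code $(Y',\Gamma')$ with $s'<\htop(Y')<s''$ and $\mathcal C(Y',\Gamma')\subseteq\mathcal C(Y,\Gamma)$, such that
$$\|\varphi_{[-k,k]}-\varphi'_{[-k,k]}\|_1\leq1/k\qquad\text{for all }\varphi,\varphi'\in\mathcal C(Y',\Gamma').$$
\end{lemma}

\begin{proof}
Let $r$ be the range of $\Gamma$ and $I:=[-k-r,k+r]$. Apply Lemma \ref{hide} with $n=|I|$ and $\varepsilon=1/(4k)$, and let $X\subseteq Y$ be the image of $\iota$. Add new tracks for the letters of $Z$, one of which indicates $\star$, and $\log_2m$ new tracks for the labels. Let $Y'$ consist of the configurations with a point of $Z$ on the letter tracks and zeros on all other tracks. Let $\Gamma'$ consist of four steps:
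\begin{enumerate}
\item Apply Hadamard gates to the label tracks, controlled by the track for $\star$.
\item Add $\iota(z,t)$ to the old tracks, where $(z,t)$ is read from the new tracks.
\item Add $\iota^{-1}(y)$ to the new tracks, where $y$ is read from the old tracks.
\item Apply $\Gamma$ to the old tracks.
\end{enumerate}
In steps 2 and 3, the local rules are extended by zero to all other words.

Let $\psi\in\mathcal S(Y')$. After step 1, a measurement yields a random $z\in Z$ with independent uniform labels. Steps 2 and 3 map $(0,z,t)$ to $(\iota(z,t),0,0)$. The state is then $\chi\otimes\mathbf0$ with $\chi\in\mathcal S(X)\subseteq\mathcal S(Y)$. Hence $(Y',\Gamma')$ is a code, and $\mathcal C(Y',\Gamma')\subseteq\mathcal C(Y,\Gamma)$.

By (c), the diagonal of $\chi_I$ is within $\varepsilon$ of $\nu$. By (b) and compactness, there is an interval $I'\supset I$ such that distinct words of $X$ on $I'$ never agree outside $I$. Let $E$ project onto the span of these words. Then $\chi(E)=1$, and $E\kb u{u'}E=0$ for all words $u\neq u'$ on $I$. So $\chi_I$ is diagonal. Any two such matrices $\chi_I$ are therefore within $4\varepsilon$ in trace norm. The claim follows, because $\alpha$ maps the algebra of $[-k,k]$ into that of $I$.
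\end{proof}

\begin{lemma}\label{repair}
From a code $(Y,\Gamma)$ one can compute a test that is passed exactly by the states in $\mathcal C:=\mathcal C(Y,\Gamma)$. One can also compute a finite interval on which there is a channel $T$ with $(\varphi_{\leq0}\otimes\varphi_{>0})\circ T\in\mathcal C$ for all $\varphi\in\mathcal C$.
\end{lemma}

\begin{proof}
Let $\Theta$ project onto the words on $\{0,1\}$ that are forbidden in $Y$. Then $\varphi\in\mathcal C$ if and only if $\Gamma^{-1}(\varphi\otimes\mathbf0)$ vanishes on all $\tau_x\Theta$. The test uses ancillas for the extra tracks. It applies the finitely many gates of $\Gamma^{-1}$ in the light cone of two neighbouring sites, and then writes the value of $\Theta$ into the ancilla at site $1$. Boolean functions are computed exactly by NOT, CNOT and Toffoli gates with further ancillas. Increasing the width supplies the ancillas, and SWAP gates bring the qubits together.

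Let $r$ be the range of $\Gamma$. Choose $R>r$ so large that any two letters of $Y$ are the ends of an allowed word on $[-R,R]$. For each word $u$ on $[-R,R]$, choose an allowed word $\hat u$, with the same end letters as $u$ whenever both are letters of $Y$.

For $\varphi\in\mathcal C$, the state $\Gamma^{-1}(\varphi_{\leq0}\otimes\varphi_{>0}\otimes\mathbf0)$ vanishes on $\tau_x\Theta$ for $|x|>r$. The channel with Kraus operators $\kb{\hat u}u$ therefore maps it into $\mathcal S(Y)$. Applying $\Gamma$ and discarding the extra tracks gives a state in $\mathcal C$. Altogether, we have appended the extra tracks, applied the Kraus operators $\alpha^{-1}(\kb{\hat u}u)$, and discarded the extra tracks. This is a channel on $[-R-r,R+r]$.
\end{proof}

To prove the theorem, choose a computable sequence of rationals $q\log2>s_0>s_1>\cdots$ with limit $s$. Let $Y_0$ be the full shift on the data tracks, and let $\Gamma_0$ be the identity. Lemma \ref{refine} gives a computable sequence of codes $(Y_k,\Gamma_k)$ with
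$$s_k<\htop(Y_k)<s_{k-1}\qquad(k\geq1).$$
The sets $\mathcal C_k:=\mathcal C(Y_k,\Gamma_k)$ are non-empty, weak$^*$ compact and decreasing, and their diameters on $[-k,k]$ tend to zero. Their intersection is therefore a single state $\omega$. Take the tests from Lemma \ref{repair}, and enlarge their widths so that they increase strictly and cover the repair intervals. Then (T1) and (T2) hold.

Since $\Gamma_k^{-1}(\omega\otimes\mathbf0)\in\mathcal S(Y_k)$, we have $s(\omega)\leq\htop(Y_k)$ for all $k$. Thus $s(\omega)\leq s$. Conversely, regard the measure of maximal entropy on $Y_k$ as a diagonal state. It yields a translation-invariant state $\omega_k\in\mathcal C_k$ with $s(\omega_k)=\htop(Y_k)>s$. As $\omega_k\to\omega$, upper semicontinuity gives $s(\omega)\geq s$. \qed

\subsection{Proof of Theorem \ref{sim}}

We first show that probes are rare. We then remove the gates from \eqref{H} by a change of basis, and finally identify the ground state. For a finite set $S\subset\Z$, put $N_S:=\prod_{x\in S}N_x$.

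\begin{lemma}\label{dilute}
Every ground state $\rho$ of $H$, of $H^0$ or of $H^0_\Lambda$ satisfies $\rho(N_S)\leq4^{-|S|}$.
\end{lemma}

\begin{proof}
The Hamiltonian has the form $\sum N_x+\lambda\sum V_x$, with $V_x$ supported in $\{x,x+1\}$ and $\|V_x\|\leq3$. Let $S\neq\emptyset$. Sum \eqref{gs} over the operators $A_u=\kb{\bl\cdots\bl}{u}$, where $u$ runs through the clock words on $S$ that contain no $\bl$. Since $\sum_uA_u^*A_u=N_S$, we obtain
$$|S|\,\rho(N_S)\leq\lambda\sum_{x:\,\{x,x+1\}\cap S\neq\emptyset}\big(3\rho(N_S)+|\rho(N_SV_x)|\big).$$
Put $F(S):=\rho(N_S)^{1/2}$ and $S_x:=S\setminus\{x,x+1\}$. Then $F(S)\leq F(S_x)$, and
$$|\rho(N_SV_x)|=|\rho(N_SV_xN_{S_x})|\leq3F(S)F(S_x).$$
The sum has at most $2|S|$ terms. Hence $F(S)\leq12\lambda\max_xF(S_x)$, with the maximum over the $x$ in the sum. By induction, $F(S)\leq(12\lambda)^{|S|/2}$.
\end{proof}

\begin{lemma}\label{flat}
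Let $\Lambda$ be a finite interval. Backward moves reduce each clock word $c$ on $\Lambda$ to a unique irreducible word, its \emph{root}. The ordered product $U_\Lambda(c)$ of the gates along a forward path from the root to $c$ does not depend on the path. The unitary $W_\Lambda:=\sum_c\kb cc\otimes U_\Lambda(c)$ satisfies
\begin{equation}\label{conj}
W_\Lambda^*H_\Lambda W_\Lambda=H^0_\Lambda+\lambda\sum_{x\in\Lambda}W_\Lambda^*P_xW_\Lambda .
\end{equation}
If $c_y=\bl$, then
\begin{equation}\label{factor}
U_\Lambda(c)=U_{\Lambda\cap(-\infty,y)}(c)\otimes1_y\otimes U_{\Lambda\cap(y,\infty)}(c).
\end{equation}
\end{lemma}

\begin{proof}
Number the sites $1,\dots,|\Lambda|$. A letter at site $x$ is given weight $x$ if it is $\sL^*$, $\rt$ or $\sR^*$, weight $-x$ if it is $\lf$, and weight $0$ otherwise. Each forward move either decreases the number of letters $\bl$, or preserves it and increases the total weight. So every sequence of backward moves terminates.

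The eight right-hand sides in \eqref{rules} are distinct. Their first letters lie in $\{\sL,\sL^*,\sa,\lf\}$, and their second letters lie in the disjoint set $\{\sR,\sR^*,\sbb,\rt\}$. Two different backward moves applicable to a word therefore act on disjoint pairs of sites. They commute, and so do their gates.

We now use induction on the maximal length of a reduction of $c$. Let two reductions begin with different moves. By the induction hypothesis, each may be continued with the first move of the other, without changing its root or its product of gates. After these two moves, they have reached the same word with the same product. So the root and $U_\Lambda(c)$ are well defined.

It follows that $U_\Lambda(c')=G\,U_\Lambda(c)$ for each forward move $c\to c'$ with gate $G$. Thus $W_\Lambda M^0_xW_\Lambda^*=M_x$, which gives \eqref{conj}. No right-hand side contains $\bl$, so no backward move involves a site carrying $\bl$. This gives \eqref{factor}.
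\end{proof}

The last sum in \eqref{conj} will be expressed through the following \emph{penalties}. For a site $x$ and a non-empty interval $J=[x_1,x_2]$, set
$$\Pi_x^{\bl}:=(1-N_x)\big(1-\kb00_{{\rm work},x}\big),\qquad
\Pi_J:=(1-N_{x_1-1})(1-N_{x_2+1})\,N_J\sum_{x\in J}W_J^*Q_xW_J .$$
Note that
\begin{equation}\label{bound}
0\leq\Pi_J\leq|J|\,N_J .
\end{equation}
A sum over $\Pi$ will run over all penalties of both kinds. We write $\varphi\otimes\mathbf0$ for a state of the fibres with data state $\varphi$ and blank work registers.

\begin{lemma}\label{probe}
For every clock word $c$ on $J$ and every $x\in J$, the data operator
\begin{equation}\label{eff}
\langle0|\,U_J(c)^*Q_xU_J(c)\,|0\rangle_{\rm work}
\end{equation}
is either zero or equal to $\tau_{x-1}(g_k)$ for some $k$ with $[x,x+R_k-1]\subseteq J$. For each $k$, there is a word $c_k$ in the sequence \eqref{orbit} for which \eqref{eff} equals $g_k$, with $J=[1,|c_k|]$ and $x=1$.
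\end{lemma}

\begin{proof}
Follow a forward path from the root to $c$, starting with blank work registers. Call an interval a probe if it was created along this path by the move $\bl\bl\to\sL^*\sR$, including the sites added to it later.

The first letter of a probe is never the second letter of a left-hand side in \eqref{rules}. Its last letter is the first letter of a left-hand side only in $\sR^*\bl$. So the probes remain disjoint, and each evolves along \eqref{orbit}. All other moves take place outside the probes and act trivially, because $G_{\rm step}$ and $G_{\rm log}$ act as the identity on blank work registers.

We claim that the $j^{\rm th}$ rightward sweep of a probe performs exactly the $j^{\rm th}$ step of the controller. Assume this for the earlier sweeps. When the sweep begins, the probe has $j+1$ sites, the machine is in one of the first $j$ cells, and all carriers and the last log are blank. Exactly one pair of neighbouring cells is active. The blank carrier travels to this pair $u$, performs the step, and takes the value $u$.

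It could act again only on a pair equal to $f(u)$. If the machine moved right, then $f(u)$ holds the machine state in its second cell, and no later pair does. If the machine moved left, no later pair holds a machine state at all. So the carrier reaches the right end without further effect. There $G_{\rm log}$ moves its value into the log. This proves the claim.

Thus $Q_x$ contributes only if $x$ is the first site of a probe whose machine is in the test state, say for the $k^{\rm th}$ time. This probe has at least $R_k$ sites, and its qubits have undergone $C_k$. Both assertions follow.
\end{proof}

By Item E, $H^0$ has a unique ground state $\kappa$. It is pure and translation-invariant, and $s(\kappa)=0$. The next lemma is the conditioning argument mentioned in the introduction.

\begin{lemma}\label{cond}
If a state $\sigma$ restricts to $\kappa$ on the clocks and vanishes on all penalties, then $\sigma=\kappa\otimes\omega\otimes\mathbf0$.
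\end{lemma}

\begin{proof}
We first show that each word $\bl\,c_k\,\bl$ has positive probability in $\kappa$. The off-diagonal entries of $H^0_\Lambda$ are non-positive, so it has a ground-state vector $\psi_\Lambda$ with non-negative entries. By uniqueness, the corresponding states converge to $\kappa$. Hence $\kappa$ is non-negative on local operators with non-negative entries.

Let the words $c,c'$ on an interval $I$ differ by one move, in either direction, and let $E,E'$ be their projections. Let $B$ be the sum of $M^0_x+M^{0*}_x$ over the bonds meeting $I$. If $\kappa(E')=0$, then stationarity (Item B) gives
$$0=\kappa\big([H^0,[H^0,E']]\big)=-2\lambda^2\kappa(BE'B).$$
Since $BE'B-E$ has non-negative entries, $\kappa(E)=0$ as well. So positivity of probabilities propagates along moves. It remains to show that the words $\bl\cdots\bl$ have positive probability.

The projection onto the words on $\Lambda$ whose root differs from $\bl$ at a site $x$ commutes with $H^0_\Lambda$ and is dominated by $N_x$. It annihilates $\psi_\Lambda$, since otherwise there would be a ground-state vector with $N_x=1$, contrary to Lemma \ref{dilute}. So all words in $\psi_\Lambda$ have root $\bl\cdots\bl$. By Lemma \ref{dilute}, there are arbitrarily long words that begin and end with $\bl$ and have positive probability in $\kappa$. Such a word is part of a word in some $\psi_\Lambda$. Backward moves do not involve its end sites, so it reduces to $\bl\cdots\bl$ within its own interval. This proves the positivity.

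Since $\kappa$ is pure, $\sigma$ is a product of $\kappa$ and a state of the fibres (Item D). From $\sigma(\Pi^{\bl}_x)=0$ and $\kappa(1-N_x)>0$, the latter has the form $\varphi\otimes\mathbf0$. By Lemma \ref{probe}, for $J=[x+1,x+|c_k|]$,
$$0=\sigma(\Pi_J)\geq\kappa\big(\kb{\bl c_k\bl}{\bl c_k\bl}\big)\,\varphi(\tau_xg_k).$$
So $\varphi$ passes all tests, and $\varphi=\omega$ by (T1).
\end{proof}

From now on, $\rho$ is an arbitrary ground state of $H$. Put $\rho^\Lambda:=\rho(W_\Lambda\,\cdot\,W_\Lambda^*)$.

\begin{lemma}\label{undress}
The limit $\sigma:=\lim_{\Lambda\uparrow\Z}\rho^\Lambda$ exists, determines $\rho$, and satisfies $\sigma(N_S)\leq4^{-|S|}$. If $\Lambda$ extends an interval $I$ by at least $r$ sites on each side, then
\begin{equation}\label{close}
\|\rho^\Lambda_I-\sigma_I\|_1\leq4^{1-r}.
\end{equation}
For every channel $T$ on a finite interval,
\begin{equation}\label{energy}
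\sigma\big(T(H^0)-H^0\big)+\lambda\sum_\Pi\sigma\big(T(\Pi)-\Pi\big)\geq0,
\end{equation}
and the series converges absolutely.
\end{lemma}

\begin{proof}
Let $A$ be supported in $I$. Let $E$ project onto the clock words that have a $\bl$ in each of the two components of $\Lambda\setminus I$. It commutes with $A$ and with all the unitaries $W$, and $\rho(1-E)\leq2\cdot4^{-r}$. Decompose $E$ according to the positions $y<y'$ of the letters $\bl$ nearest to $I$ on either side. By \eqref{factor}, on each part and for every $\Lambda'\supseteq\Lambda$,
\begin{equation}\label{local}
W_{\Lambda'}AW_{\Lambda'}^*=W_{(y,y')}AW_{(y,y')}^*,\qquad W_{\Lambda'}^*AW_{\Lambda'}=W_{(y,y')}^*AW_{(y,y')} .
\end{equation}
The first identity gives $|\rho^{\Lambda'}(A)-\rho^\Lambda(A)|\leq4^{1-r}\|A\|$. This proves convergence and \eqref{close}. The second gives $|\rho^{\Lambda'}(W_\Lambda^*AW_\Lambda)-\rho(A)|\leq4^{1-r}\|A\|$, so that $\rho(A)=\lim_\Lambda\sigma(W_\Lambda^*AW_\Lambda)$. Finally, $N_S$ commutes with $W_\Lambda$, so $\rho^\Lambda$ and $\sigma$ inherit the bound of Lemma \ref{dilute}.

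Let $T$ have Kraus operators $A_i$ supported in $I$. The channel with Kraus operators $W_\Lambda A_iW_\Lambda^*$ does not lower the energy of $\rho$ (Item B). Apart from $H_\Lambda$, it affects only the two hopping terms across the ends of $\Lambda$. Define $E'$ like $E$, but with the two end sites of $\Lambda$ excluded. Then $E'$ commutes with these hopping terms and with the Kraus operators. By \eqref{local}, on the range of $E'$ the Kraus operators commute with the hopping terms. So the change of these terms is $O(4^{-r})$, and
\begin{equation}\label{finite}
\rho^\Lambda\big((T-{\rm id})(W_\Lambda^*H_\Lambda W_\Lambda)\big)\geq-O(4^{-r}).
\end{equation}

Insert \eqref{conj}, and sort the sites with $N_x=1$ by the maximal interval $J\subseteq\Lambda$ without $\bl$ that contains them. By \eqref{factor}, $\sum_xW_\Lambda^*P_xW_\Lambda$ is the sum of the penalties supported in $\Lambda$, plus similar terms for the intervals $J$ that contain an end site of $\Lambda$. These extra terms also obey \eqref{bound}. Only terms whose support meets $I$ contribute to \eqref{finite}. Since $T(N_J)\leq N_{J\setminus I}$, the contribution of $J$ is at most $|J|4^{|I|-|J|}$ in absolute value. The extra terms that meet $I$ have $|J|\geq r$. Dominated convergence as $\Lambda\uparrow\Z$ gives \eqref{energy}.
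\end{proof}

We now show, in three steps, that $\sigma=\kappa\otimes\omega\otimes\mathbf0$. Below, $O(1)$ denotes a bound independent of the interval $I$.

\medskip\noindent\emph{Step 1: the excess energy is finite.}
Apply \eqref{energy} to the channel that replaces the state on $I$ by $(\kappa\otimes\omega\otimes\mathbf0)_I$. In the new state, the penalties supported in $I$ vanish, by Lemma \ref{probe}. The new state is a product over $I$ and its complement, so $N_S$ still has expectation at most $4^{-|S|}$. By \eqref{bound}, the penalties crossing the ends of $I$ then sum to $O(1)$. Therefore
$$\sigma(H^0_I)+\lambda\sum_{{\rm supp}\,\Pi\subseteq I}\sigma(\Pi)\leq\kappa(H^0_I)+O(1).$$
Let $e_I$ be the lowest eigenvalue of $H_I^0$. Replacing $\kappa$ on $I$ by a ground-state vector of $H^0_I$ cannot lower its energy, so $\kappa(H^0_I)\leq e_I+O(1)$. We conclude that
\begin{equation}\label{fin}
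\sigma(H^0_I)\leq e_I+O(1),\qquad\mathcal E:=\sum_\Pi\sigma(\Pi)<\infty .
\end{equation}

\noindent\emph{Step 2: the state at infinity.}
We claim that
\begin{equation}\label{asym}
\sigma\circ\tau_x\to\kappa\otimes\omega\otimes\mathbf0\qquad\text{as }|x|\to\infty .
\end{equation}
Let $\sigma'$ be a limit along a sequence with $|x_j|\to\infty$. Suppose that its restriction to the clocks is not a ground state of $H^0$. By Item B, some channel lowers its energy by $\delta>0$. For large $j$, the translate of this channel by $x_j$ lowers the clock energy of $\sigma$ by at least $\delta/2$. For well separated translates, these gains add up. This contradicts the first bound in \eqref{fin}.

So $\sigma'$ restricts to $\kappa$. It vanishes on all penalties, since $\mathcal E<\infty$. Lemma \ref{cond} now gives \eqref{asym}.

\medskip\noindent\emph{Step 3: there are no defects.}
Fix $k$ and a channel $T^0$ that acts on finitely many clocks only. For large $n$, let $\sigma_n$ be obtained from $\sigma$ as follows. Apply $T^0$ to the clocks. Replace the state of the fibres on $(-n,n]$ by $\omega\otimes\mathbf0$. Then apply to the data the translates of the repair channel $T_k$ by $n$ and by $-n$. By \eqref{energy},
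\begin{equation}\label{trial}
\lambda\mathcal E\leq\sigma\big(T^0(H^0)-H^0\big)+\lambda\sum_\Pi\sigma_n(\Pi).
\end{equation}
We divide the penalties into three groups, according to the position of their supports relative to the intervals $\Delta_\pm:=[\pm n-R_k,\pm n+R_k]$.

Those strictly between $\Delta_-$ and $\Delta_+$ vanish by Lemma \ref{probe}, whatever the state of the clocks.

Those beyond $\Delta_-$ or $\Delta_+$ have the same expectations as in $\sigma$. Their sum tends to zero as $n\to\infty$, because $\mathcal E<\infty$.

For those that meet $\Delta_\pm$, we use \eqref{asym}. It implies that
$$\sigma_n\circ\tau_{\pm n}\to\kappa\otimes\varphi_k\otimes\mathbf0,\qquad\varphi_k:=(\omega_{\leq0}\otimes\omega_{>0})\circ T_k .$$
Moreover, $\sigma_n(\Pi_J)\leq{\rm const}\,|J|4^{-|J|}$, with a constant depending only on $T^0$. So we may pass to the limit in the sum. By (T2), $\varphi_k$ passes the first $k$ tests. By Lemma \ref{probe}, only the penalties $\Pi_J$ with $|J|\geq R_{k+1}>R_k$ survive in the limit. Hence
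$$\limsup_{n\to\infty}\sum_\Pi\sigma_n(\Pi)\leq2\sum_{j>R_k}(2R_k+j+2)\,j\,4^{-j}.$$

The right side tends to zero as $k\to\infty$. Thus \eqref{trial} yields
$$0\leq\lambda\mathcal E\leq\sigma\big(T^0(H^0)-H^0\big)$$
for every clock channel $T^0$. Taking $T^0={\rm id}$ gives $\mathcal E=0$. Taking $T^0$ arbitrary shows that $\sigma$ restricts to a ground state of $H^0$, that is, to $\kappa$. By Lemma \ref{cond}, $\sigma=\kappa\otimes\omega\otimes\mathbf0$.

\medskip
Since $\sigma$ determines $\rho$, and ground states exist, $H$ has exactly one ground state. It is therefore translation-invariant.

It remains to compute its entropy. Let $\Lambda$ extend $I$ by $r$ sites on each side. The matrices $\rho_\Lambda$ and $\rho^\Lambda_\Lambda$ are unitarily equivalent. By \eqref{close} and Item A,
$$|S(\rho_\Lambda)-S(\sigma_I)|\leq2r\log D+4^{1-r}|I|\log D+\log2 .$$
Divide by $|I|$, let $|I|\to\infty$, and then let $r\to\infty$. This gives $s(\rho)=s(\sigma)=s(\kappa)+s(\omega)=s(\omega)$. All matrix elements in \eqref{H} lie in $\mathbb Q(\sqrt2)$. \qed

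\subsection{Proofs of Theorem \ref{main} and Corollary \ref{third}}

Theorems \ref{tower} and \ref{sim} show that (ii) implies (i).

Now let $h$ be any nearest-neighbour interaction with a unique ground state $\rho$. By Item B, $\rho$ is pure. In the notation of Item C, the variational principle gives
\begin{equation}\label{var}
s(\rho)\leq p(\beta)+\beta e_0=s(\rho_\beta)-\beta\big(\rho_\beta(h)-e_0\big)\leq s(\rho_\beta).
\end{equation}
In particular, $\rho_\beta(h)-e_0\leq\beta^{-1}\log D$. So every limit point of $\rho_\beta$ as $\beta\to\infty$ minimizes the energy density and is a ground state. Hence $\rho_\beta\to\rho$. By \eqref{var} and upper semicontinuity, $s(\rho_\beta)\to s(\rho)$. The assertion on Haag duality follows from the equivalence \cite[Theorem 2.2]{LvL} quoted in the introduction. This proves the corollary.

We have also shown that $s(\rho)=\inf_{\beta\in\mathbb N}\big(p(\beta)+\beta e_0\big)$. The open chain with $n$ sites approximates $p(\beta)$ and $e_0$ within $\beta\|h\|/n$ and $\|h\|/n$, respectively. If $h$ has algebraic entries, the numbers $p(\beta)+\beta e_0$ can therefore be computed to any accuracy, uniformly in $\beta$. Their infimum is right-computable. Thus (i) implies (ii).

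The last assertion of the theorem follows from Item A, with $s=\log 2$. \qed

\appendix
\section{Some basic facts}\label{App}

\begin{itemize}
\item[A.] For a translation-invariant state, $s(\rho)=\inf_nS(\rho_{[1,n]})/n$. Hence $s$ is weak$^*$ upper semicontinuous. Tracing out a factor of dimension $d$ changes the entropy by at most $\log d$. In dimension $d$, one has $|S(\rho)-S(\rho')|\leq\|\rho-\rho'\|_1\log d+\log2$. See \cite{BR,OP}.

\item[B.] The ground states form a non-empty face of the state space, so a unique ground state is pure. Limits of finite-volume ground states are ground states. Every ground state satisfies $\rho([H,A])=0$ for local $A$. See \cite{BR}.

A state is a ground state if and only if $\rho(T(H)-H)\geq0$ for all channels $T$ on finite intervals. Necessity follows from $T(H)-H=\sum_iA_i^*[H,A_i]$. For sufficiency, unitary channels near the identity give $\rho([H,A])=0$. Differentiating at time zero the semigroup of channels generated by $B\mapsto A^*BA-\frac12(A^*AB+BA^*A)$ then gives \eqref{gs}.

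\item[C.] The pressure $p(\beta):=\lim_nn^{-1}\log{\rm tr}\,e^{-\beta H_{[1,n]}}$ is the maximum of $s(\varphi)-\beta\varphi(h)$ over translation-invariant states. The maximizers are the translation-invariant equilibrium states. A translation-invariant state is a ground state if and only if it attains the minimum $e_0$ of $\varphi(h)$ over such states \cite[Theorem 6.2.58]{BR}.

\item[D.] A state $\sigma$ on a tensor product whose restriction $\kappa$ to the first factor is pure is a product state. Indeed, for $0\leq B\leq1$, the positive functional $A\mapsto\sigma(A\otimes B)$ is dominated by $\kappa$, and hence proportional to it.

\item[E.] Let $N$ be an on-site projection with one-dimensional kernel, and let $V$ be a self-adjoint nearest-neighbour operator. For sufficiently small $|\lambda|$, the Hamiltonian $\sum_x(N_x+\lambda V_x)$ has exactly one ground state in the sense of \eqref{gs} \cite{Ya}. Its restrictions to finite intervals have non-degenerate ground states and a uniform spectral gap \cite{FP}. By the area law \cite{Ha}, the entropies of subintervals in these states are uniformly bounded. So the infinite-volume ground state has entropy density zero.

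\item[F.] A \emph{Markov shift} is the set of bi-infinite vertex paths in a finite directed graph. It is \emph{mixing} if some power of the adjacency matrix has only positive entries. Its entropy $\htop$ is the exponential growth rate of the number of allowed words, and some invariant measure attains it. A \emph{sliding block code} is a translation-covariant map given by a local rule. See \cite{LM}.
\end{itemize}

\end{document}
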